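# Zero-temperature Ising coarsening: clustering in the plane and the Lifshitz exponent in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that zero-temperature Glauber dynamics on $\mathbb Z^2$, started from independent spins, clusters: the density of domain walls tends to zero, at an explicit rate. From a symmetric start, the law therefore converges to $\frac12\delta_++\frac12\delta_-$. This proves a 2002 conjecture of Camia, De Santis and Newman. We also prove that in every dimension $d\ge2$ a cubic droplet of side $L$ survives for time $L^{2-o(1)}$. This matches the known upper bound, whereas for $d\ge4$ only a linear lower bound was known. Finally, we show that in no dimension can coarsening from a symmetric start have an exponent larger than $1/2$.

## 1. Introduction

Let $d\ge2$ and $\sigma\in\{\pm1\}^{\mathbb Z^d}$. A *wall* is a nearest-neighbour bond whose endpoints have opposite spins. Let $k_x(\sigma)$ be the number of walls at $x$, and let $\sigma^x$ be $\sigma$ with the spin at $x$ flipped. Zero-temperature Glauber dynamics, or coarsening dynamics, flips the spin at $x$ at rate
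$$c_x(\sigma)=\begin{cases}1&k_x>d,\\ 1/2&k_x=d,\\ 0&k_x<d.\end{cases}$$
Unless stated otherwise, the initial spins are independent and equal $+1$ with probability $p$. The *wall density* is
$$\rho(t)=\sum_{i=1}^d\mathbb P\big(\sigma_0(t)\ne\sigma_{e_i}(t)\big).$$

Damron, Kogan, Newman and Sidoravicius [DKNS] studied this process on slabs, as a step from $\mathbb Z^2$ towards $\mathbb Z^3$. On a slab of thickness at least two, some spins of each sign fixate, so walls persist at positive density. On $\mathbb Z^d$, at least in low dimensions, the opposite is predicted [Br]. Walls should move by curvature, a droplet of size $L$ should disappear in time of order $L^2$ (the *Lifshitz law*), and $\rho(t)$ should be of order $t^{-1/2}$ when $p=1/2$. Yet even on $\mathbb Z^2$ it was not known that $\rho(t)\to0$.

### Previous results

*Random initial states.* For $d=2$ and $p=1/2$, Nanda, Newman and Stein [NNS] proved that every spin flips infinitely often. Camia, De Santis and Newman [CDN] proved that every subsequential limit law is supported on absorbing states and gives mass at least $1/4$ to each constant state.

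The absorbing states also include all patterns of horizontal or vertical stripes of widths at least two. It was conjectured in [CDN] that these carry no mass, or equivalently that $\rho(t)\to0$. This was known for $p$ close to $0$ or $1$, by the fixation theorem of Fontes, Schonmann and Sidoravicius [FSS].

*Droplets.* Start with minus spins on $\{1,\dots,L\}^d$ and plus spins elsewhere. Let $\tau_L$ be the time at which the last minus spin disappears.

- For $d=2$, $\tau_L$ is of order $L^2$ [FSS, CMST], with exact asymptotics in [LST].
- For $d=3$, Caputo, Martinelli, Simenhaus and Toninelli [CMST] proved that it is $L^2$ up to logarithmic factors.
- For $d\ge4$, Lacoin [La] proved that $\tau_L\le L^2(\log L)^{10}$ with high probability. He noted that the best lower bound was the trivial one, $cL$, and asked for any improvement.

### New results

**Theorem 1 (clustering).** *Let $d=2$. There are constants $c,C>0$ such that, for all $p\in[0,1]$ and $t\ge2$,*
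$$\rho(t)\le C(\log t)^{-c}.$$
*In particular, for $p=1/2$ the law of $\sigma(t)$ converges weakly to $\frac12\delta_++\frac12\delta_-$.*

**Theorem 2 (Lifshitz exponent).** *For every $d\ge2$, $L\ge2$ and $T>0$,*
$$\mathbb P(\tau_L\le T)\le C_d\,\frac{\sqrt{T\log L}}{L}.$$
*Together with the upper bounds above, this gives $\log\tau_L/\log L\to2$ in probability in every dimension $d\ge2$.*

**Theorem 3 (coarsening is at most diffusive).** *For every $d\ge2$ and $p=1/2$,*
$$\limsup_{t\to\infty}\ t^{1/2}(\log t)^2\rho(t)=\infty .$$

The only earlier lower bound on $\rho$ that I know is the elementary $c/t$ given by finite speed of propagation.

The rate in Theorem 1 is far from the predicted $t^{-1/2}$. Two further problems recalled in [DKNS] are not settled here: whether spins fixate for $d\ge3$ and $p=1/2$, and whether every $p>1/2$ leads to fixation at $+1$.

### Method

Stripes are absorbing, so local stability arguments cannot exclude them. The proof of Theorem 1 instead combines three facts on the scale $\sqrt t$.

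1. Walls move at most diffusively. Unless many are destroyed, they remain evenly spread on a large multiple of this scale.
2. With probability bounded below, a box of this size meets only minus clusters of diameter $O(\sqrt t)$. This uses the general Russo–Seymour–Welsh theorem of Köhler-Schindler and Tassion [KT].
3. Walls of clusters of diameter at most $R$ produce entropy at a rate of order at least $R^{-2}$ per wall.

If $\rho$ were nearly constant, entropy would therefore be produced at a rate of order at least $\rho/t$. Over a long time range, this exceeds the available free energy.

The use of entropy production goes back to Holley [Ho] and to Guo, Papanicolaou and Varadhan [GPV]. Inequality (1) below is a speed limit of the kind found in [SFS]. Theorem 3 is in the spirit of Kohn and Otto [KO], and Lemma 6 is a lattice analogue of Brakke's inequality for curvature flow. The main new estimate is Proposition 5.

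Throughout, $C$ denotes a constant depending only on $d$.

## 2. Standard facts

See [Li] for background.

**(F1) Locality.** The process is a translation-equivariant function of independent data at the sites: initial spins, Poisson clocks and tie-breaking coins. Its law is invariant under lattice symmetries. Outside an event of probability at most $(Ct/r)^r$, the trajectory at $x$ up to time $t$ is determined by the data within distance $r$ of $x$.

Hence local probabilities for the process on the torus $(\mathbb Z/n\mathbb Z)^d$ converge to those on $\mathbb Z^d$. Also, for $d=2$, $s\ge1$ and every bond $b$,
$$\sum_{b'}\big|\operatorname{Cov}(\mathbf 1\{b\text{ is a wall at time }s\},\mathbf 1\{b'\text{ is a wall at time }s\})\big|\le Cs^2 .$$

**(F2) Monotonicity.** The law of $\sigma(t)$ is stochastically increasing in $p$. By Harris's theorem [Ha] it is positively associated: increasing events are nonnegatively correlated.

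**(F3) Energy.** A flip at $x$ changes the number of walls by $2d-2k_x$. Hence, as in [NNS],
$$\rho'(t)\le-2\,\mathbb P\big(k_0(\sigma(t))>d\big).$$

## 3. Entropy production and the proofs of Theorems 2 and 3

In this section the dynamics runs on a set of $N$ sites. This set is either a torus or a cube with plus spins outside it. Let $H(\sigma)$ be the number of walls.

For a probability measure $\mu$ on configurations, put
$$I_x(\sigma)=\Big(\sqrt{\mu(\sigma)c_x(\sigma)}-\sqrt{\mu(\sigma^x)c_x(\sigma^x)}\Big)^2,\qquad \mathcal D(\mu)=\sum_x\sum_{\{\sigma,\sigma^x\}}I_x(\sigma),$$
where the inner sum is over unordered pairs. Thus
$$I_x(\sigma)=\mu(\sigma)\ \text{ if }k_x>d,\qquad I_x(\sigma)=\tfrac12\big(\sqrt{\mu(\sigma)}-\sqrt{\mu(\sigma^x)}\big)^2\ \text{ if }k_x=d.$$

Let $\mu_t$ be the law at time $t$, and let $h(t)=\mathbb EH(\sigma(t))$.

**Lemma 4.** *For any initial law, any $0\le t_1<t_2$ and any $\beta,\gamma\ge0$,*
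$$\int_{t_1}^{t_2}\mathcal D(\mu_t)\,dt\le\beta\big(h(t_1)-h(t_2)\big)+\gamma h(t_2)+\log2+2dNe^{-\gamma}+Nt_2e^{-2\beta}.$$

*Proof.* Let $S(t)=-\sum_\sigma\mu_t(\sigma)\log\mu_t(\sigma)$. For $t>0$, the support of $\mu=\mu_t$ does not depend on $t$ and is closed under flips of positive rate. Summing over this support,
$$\frac d{dt}(\beta h-S)=\sum_{\sigma,x}\mu(\sigma)c_x(\sigma)\Big[\log\frac{\mu(\sigma^x)}{\mu(\sigma)}+\beta\big(H(\sigma^x)-H(\sigma)\big)\Big].$$

Write $a=\mu(\sigma)$ and $a'=\mu(\sigma^x)$. A pair with $k_x=d$ contributes
$$-\tfrac12(a-a')(\log a-\log a')\le-2\big(\sqrt a-\sqrt{a'}\big)^2\le-I_x(\sigma).$$
A pair with $k_x(\sigma)>d$ contributes at most
$$a\log(e^{-2\beta}a'/a)\le e^{-2\beta}a'-a=e^{-2\beta}a'-I_x(\sigma).$$
Therefore $(\beta h-S)'\le-\mathcal D(\mu_t)+Ne^{-2\beta}$.

Integrate this inequality and use $S(t_1)\ge0$. It remains to bound $S(t_2)$. A configuration is determined up to sign by its walls, and there are at most $2dN$ bonds that can be walls. Jensen's inequality then gives
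$$S(t_2)-\gamma h(t_2)\le\log\sum_\sigma e^{-\gamma H(\sigma)}\le\log2+2dNe^{-\gamma}.\qquad\blacksquare$$

Now start from a fixed configuration $\eta$, and let $f(\sigma)$ be the number of sites where $\sigma$ differs from $\eta$. Each flip changes $f$ by $\pm1$. By Cauchy–Schwarz,
$$\frac d{dt}\mathbb Ef(\sigma(t))\le\sum_x\sum_{\{\sigma,\sigma^x\}}\big|\mu_t(\sigma)c_x(\sigma)-\mu_t(\sigma^x)c_x(\sigma^x)\big|\le\Big(2\,\mathcal D(\mu_t)\,\mathbb E\sum_xc_x(\sigma(t))\Big)^{1/2}.$$
Since $c_x\le k_x/2$ and $H$ never increases, we have $\sum_xc_x\le H(\eta)$. Apply Cauchy–Schwarz in time, and then Lemma 4 with $\gamma=\beta$. This gives
$$\big(\mathbb Ef(\sigma(T))\big)^2\le2TH(\eta)\Big[\beta H(\eta)+\log2+2dNe^{-\beta}+NTe^{-2\beta}\Big].\tag{1}$$

**Proof of Theorem 2.** Spins outside the cube never flip, since each has at most one minus neighbour. We may assume $T\le L^2$, as the bound is otherwise trivial.

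Use (1) with $N=L^d$, $H(\eta)=2dL^{d-1}$ and $\beta=2\log L$. The bracket is at most $CL^{d-1}\log L$, so
$$\mathbb Ef(\sigma(T))\le CL^{d-1}\sqrt{T\log L}.$$
On $\{\tau_L\le T\}$ we have $f(\sigma(T))=L^d$. Markov's inequality finishes the proof. $\blacksquare$

**Proof of Theorem 3.** Let $t\ge2$. On the torus, apply (1) conditionally on $\eta=\sigma(t)$, with $T=t$ and $\beta=3\log t$. Take square roots, average over $\eta$ using Cauchy–Schwarz, divide by $N$, and let the torus grow. We obtain
$$\mathbb P\big(\sigma_0(2t)\ne\sigma_0(t)\big)\le\Big(2t\rho(t)\big[3\rho(t)\log t+Ct^{-3}\big]\Big)^{1/2}\le C\sqrt{t\log t}\,\rho(t)+C/t .$$

Suppose that $\rho(t)=O(t^{-1/2}(\log t)^{-2})$. Then the right side is summable along $t=2^j$. By Borel–Cantelli, $\sigma_x(2^j)$ almost surely has a limit $\sigma_x^\infty$ for every $x$.

Since $\rho(t)\to0$, the configuration $\sigma^\infty$ is constant. By symmetry it is all plus with probability $1/2$. This is a translation-invariant event of the independent data, which contradicts ergodicity. $\blacksquare$

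## 4. Small clusters produce entropy

From now on $d=2$. A *cluster* is a nearest-neighbour connected component of minus sites. A wall *belongs* to the cluster of its minus endpoint. A cluster is *$R$-small* if it lies in a translate of $\{0,\dots,R\}^2$.

**Proposition 5.** *Let $R,\ell\ge1$ be integers and let $n>10(R+\ell)$. Let $\mu$ be any translation-invariant probability measure on configurations on $(\mathbb Z/n\mathbb Z)^2$, and put $D=\mathcal D(\mu)/n^2$. Let $\rho$ be the expected number of walls per site, and let $\rho_R$ be the expected number per site of walls belonging to $R$-small clusters. Then, for an absolute constant $C_1$,*
$$\rho_R\le C_1R\,\big(\ell^2D+\rho/\ell^2\big).$$

*Proof.* Put $\varepsilon=\ell^2D+\rho/\ell^2$, so that $D\le\varepsilon$ and $2\sqrt{\rho D}\le\varepsilon$. We write "small" for "$R$-small".

A *plaquette* is a $2\times2$ square of sites. It contains an even number of walls. A non-constant plaquette is therefore of one of three kinds:

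- *checkered*, with four walls;
- *flat*, with two parallel walls;
- a *turn*, with two walls meeting at a site, called its *apex*.

In a flat plaquette or a turn, the minus sites are connected. Both walls then belong to the same cluster, and we say that the plaquette belongs to that cluster.

**Step 1: three consequences of the definition of $D$.** By translation invariance, the sum of $I_x$ over unordered pairs equals $D$ for each $x$. In particular,
$$\mu(k_x\ge3)\le D.\tag{2}$$

The mean of $k_x$ is $2\rho$, so $\mu(k_x=2)\le\rho$. Cauchy–Schwarz gives
$$\sum_{\sigma:\,k_x=2}|\mu(\sigma)-\mu(\sigma^x)|\le\sqrt{4D}\,\sqrt{4\rho}\le2\varepsilon.\tag{3}$$

For the third consequence, fix a site $x$ and a sign $\theta$. Let $E_0,\dots,E_j$ be disjoint events. Suppose that, for each $i<j$, we have $\sigma_x=\theta$ and $k_x\ge2$ on $E_i$, and that flipping $x$ maps $E_i$ into a translate of $E_{i+1}$. Then
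$$\mu(E_0)\le2\mu(E_j)+4jD.\tag{4}$$

To see this, note that $\sqrt{\mu(\sigma)}\le\sqrt{\mu(\sigma^x)}+\sqrt{2I_x(\sigma)}$ whenever $k_x\ge2$. Put $D_i=\sum_{\sigma\in E_i}I_x(\sigma)$. Minkowski's inequality gives
$$\sqrt{\mu(E_i)}\le\sqrt{\mu(E_{i+1})}+\sqrt{2D_i}.$$
Since $\sum_{i<j}D_i\le D$, we get $\sqrt{\mu(E_0)}\le\sqrt{\mu(E_j)}+\sqrt{2jD}$, which implies (4).

**Step 2: a given plaquette is checkered with probability at most $C\varepsilon$.** Take $x=(1,1)$. For $1\le m<2\ell$, let $A_m$ be the event that
$$\sigma_{(0,1)}=\sigma_{(m+1,1)}=-\theta,\qquad \sigma_{(i,1)}=\theta\ \text{ and }\ \sigma_{(i,0)}=-\theta\quad(1\le i\le m).$$
These events are disjoint, and $k_x\ge2$ on each of them. For $m\ge2$, flipping $x$ maps $A_m$ into a translate of $A_{m-1}$. On $A_1$ we have $k_x\ge3$. By (2) and (4),
$$\mu(A_m)\le4mD.\tag{5}$$
The same proof applies with rows $0$ and $1$ exchanged.

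For $0\le j\le\ell$, let $B_j$ be the event that
$$\sigma_{(0,1)}=-\theta,\qquad\sigma_{(i,1)}=\theta\quad(1\le i\le2\ell-j),$$
$$\sigma_{(-j,0)}=\theta,\qquad\sigma_{(i,0)}=-\theta\quad(-j<i\le2\ell-j).$$
These events are disjoint, because row $0$ determines $j$. On each of them $k_x\ge2$. For $j<\ell$, flipping $x$ maps $B_j$ into a translate of $B_{j+1}$.

All the $B_j$ are contained in
$$B=\{\sigma_{(0,1)}=-\theta;\ \ \sigma_{(i,1)}=\theta\text{ and }\sigma_{(i,0)}=-\theta\text{ for }1\le i\le\ell\}.$$
An occurrence of $B$ specifies $\ell$ walls between rows $0$ and $1$. Distinct translates of $B$ occurring in one configuration specify disjoint sets of walls. Hence $\mu(B)\le\rho/\ell$, and some $j\le\ell$ has $\mu(B_j)\le\rho/\ell^2$. By (4),
$$\mu(B_0)\le2\rho/\ell^2+4\ell D.\tag{6}$$

Suppose now that $\{0,1\}^2$ is checkered, that $\sigma_x=\theta$, and that $B_0$ fails. Let $m$ be maximal such that $(\sigma_{(i,1)},\sigma_{(i,0)})=(\theta,-\theta)$ for $1\le i\le m$. Then $1\le m<2\ell$, and one of the following holds:

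- $\sigma_{(m+1,1)}=-\theta$, so $A_m$ occurs;
- $\sigma_{(m+1,0)}=\theta$, so $A_m$ occurs with the rows exchanged and $\theta$ replaced by $-\theta$.

Summing (5) over $m<2\ell$ and adding (6), for both signs, proves the claim.

**Step 3: regular corners.** Call $x$ a *corner* if it has exactly two walls and they are perpendicular. Call a corner *regular* if no plaquette containing $x$ is checkered in $\sigma$ or in $\sigma^x$. Flipping $x$ preserves the property that $x$ is a regular corner.

Call $x$ *bad* if $k_x\ge3$ or if $x$ is a non-regular corner. By (2), (3) and Step 2,
$$\mu(x\text{ is bad})\le C\varepsilon.\tag{7}$$
The apex of a turn is either bad or a regular corner. A regular corner is the apex of exactly one turn.

A regular corner $x$ has exactly two minus neighbours, $x+u$ and $x+v$, where $u$ is a horizontal and $v$ a vertical unit vector. The site $x+u+v$ is also minus. Otherwise these four sites would form a checkered plaquette in whichever of $\sigma,\sigma^x$ has a plus at $x$.

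Thus $x+u$ and $x+v$ are connected without using $x$. Let $\Gamma_x$ be their cluster. The turn with apex $x$ belongs to $\Gamma_x$.

Flipping $x$ only adds $x$ to $\Gamma_x$ or removes it. Since $x$ shares a row with $x+u$ and a column with $x+v$, *the flip changes neither the rows nor the columns occupied by $\Gamma_x$*. In particular, it does not affect whether $\Gamma_x$ is small.

**Step 4: flat plaquettes.** Let $F$ be the expected number per site of flat plaquettes belonging to small clusters. We show that
$$F\le CR\varepsilon.\tag{8}$$
We count the flat plaquettes whose walls have the form $\{z,z+e_2\}$. The other orientation is handled in the same way.

For each small cluster, number its columns starting from $0$ at its left side. Divide its walls of the form $\{z,z+e_2\}$ into *runs*: maximal sequences in which consecutive walls lie in a common flat plaquette. A run from column $i$ to column $i'$ contains $i'-i$ flat plaquettes. We can therefore count flat plaquettes by giving weight $+i'$ to the right end of each run and weight $-i$ to its left end. All weights have absolute value at most $R$.

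The plaquette just beyond an end of a run is either checkered or a turn whose apex lies in the end column. Conversely, each turn belonging to the cluster marks exactly one end of a run. This is a right end if the horizontal wall at the apex points to the right, and a left end otherwise.

If $x$ is a regular corner and $\Gamma_x$ is small, let $g_x(\sigma)$ be the weight of the corresponding end. Otherwise put $g_x(\sigma)=0$. The number of flat plaquettes being counted is then at most
$$\sum_xg_x+4R\,\#\{\text{bad sites}\}+2R\,\#\{\text{checkered plaquettes}\}.$$

Flipping a regular corner reverses the direction of its horizontal wall. By Step 3, it leaves the column number unchanged. Hence $g_x(\sigma^x)=-g_x(\sigma)$, and (3) gives
$$\Big|\sum_\sigma\mu(\sigma)g_x(\sigma)\Big|=\frac12\Big|\sum_\sigma\big(\mu(\sigma)-\mu(\sigma^x)\big)g_x(\sigma)\Big|\le R\varepsilon.$$
Together with (7) and Step 2, this proves (8).

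**Step 5: turns.** Let $E$ be the event that $x$ is a regular corner and $\Gamma_x$ is small. It is invariant under flipping $x$.

On $E$, consider the plaquette $\{x,\ x+u,\ x-v,\ x+u-v\}$. Its diagonally opposite sites $x+u$ and $x-v$ are minus and plus respectively. It is therefore flat exactly when $\sigma_x\ne\sigma_{x+u-v}$. This holds in exactly one of $\sigma$ and $\sigma^x$, and in that configuration the plaquette belongs to $\Gamma_x$.

The part of $E$ on which this plaquette is flat has probability at most $4F$. The rest of $E$ is the image of that part under flipping $x$. By (3),
$$\mu(E)\le8F+2\varepsilon.\tag{9}$$

Every wall of a small cluster lies in a checkered plaquette, a turn with a bad apex, or a plaquette counted in (8) or (9). Adding these bounds gives $\rho_R\le CR\varepsilon$. $\blacksquare$

We now pass to $\mathbb Z^2$. Let $\mu_t^{(n)}$ be the law at time $t$ on the torus of side $n$, started from independent spins, and put
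$$D(t)=\liminf_{n\to\infty}n^{-2}\mathcal D(\mu_t^{(n)}).$$
Let $\rho_R(t)$ be the density on $\mathbb Z^2$ of walls belonging to $R$-small clusters. It is the expectation of a local function, so (F1) and Proposition 5 give
$$\rho_R(t)\le C_1R\big(\ell^2D(t)+\rho(t)/\ell^2\big)\qquad\text{for all integers }R,\ell\ge1.\tag{10}$$
Lemma 4 and Fatou's lemma give
$$\int_{t_1}^{t_2}D(t)\,dt\le\beta\big(\rho(t_1)-\rho(t_2)\big)+\gamma\rho(t_2)+4e^{-\gamma}+t_2e^{-2\beta}.\tag{11}$$

## 5. Walls move at most diffusively

Fix a smooth function $\psi:\mathbb R^2\to[0,1]$ that equals $1$ on $[-\frac12,\frac12]^2$ and vanishes outside $[-1,1]^2$. For an integer $R\ge4$, put $\varphi(z)=\psi(z/R)$ and
$$X(\sigma)=\sum_{\text{walls }b}\varphi(m_b),\qquad X_t=X(\sigma(t)),$$
where $m_b$ is the midpoint of $b$. Note that $\mathbb EX_s\ge R^2\rho(s)$.

**Lemma 6.** *There is an absolute constant $C_2$ such that, for $1\le s\le t$,*
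$$\mathbb E|X_t-\mathbb EX_s|\le C_2\Big(t\rho(s)+R^2\big(\rho(s)-\rho(t)\big)+Rs\Big).$$

*Proof.* Let $\Lambda=[-2R,2R]^2\cap\mathbb Z^2$, and define
$$\Delta_x=X(\sigma^x)-X(\sigma),\qquad Y(\sigma)=R^{-2}\sum_{x\in\Lambda}k_x+\#\{x\in\Lambda:k_x\ge3\}.$$
We claim that
$$\Big|\sum_xc_x\Delta_x\Big|\le CY,\qquad\sum_xc_x\Delta_x^2\le CY.\tag{12}$$

We always have $|\Delta_x|\le4$, and $\Delta_x=0$ for $x\notin\Lambda$. If $k_x=2$, let $w_x$ be the sum of the two unit vectors pointing from $x$ along its walls. Taylor's formula gives
$$\Delta_x=-\nabla\varphi(x)\cdot w_x+O(R^{-2}).$$
Since $|\nabla\varphi|\le C/R$, this proves the second bound in (12). For the first bound, it remains to show that
$$\tfrac12\sum_{x:\,k_x=2}\nabla\varphi(x)\cdot w_x=O(Y).$$

For a plaquette $Q$ with centre $q$, call $(x,Q)$ an *angle* if $x\in Q$ and both bonds of $Q$ at $x$ are walls. A corner has exactly one angle, and for it $w_x=2(q-x)$. Any other site with $k_x=2$ has $w_x=0$ and no angle. All remaining angles are at sites with $k_x\ge3$.

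Every plaquette satisfies
$$\sum_{x:\,(x,Q)\text{ an angle}}(q-x)=\sum_{\text{walls }b\subset Q}(q-m_b).$$
Indeed, both sides vanish for constant, flat and checkered plaquettes. For a turn with apex $x$, both equal $q-x$. Since $\nabla\varphi(x)=\nabla\varphi(q)+O(R^{-2})$, it follows that
$$\tfrac12\sum_{x:\,k_x=2}\nabla\varphi(x)\cdot w_x=\sum_{\text{walls }b}\ \sum_{Q\supset b}\nabla\varphi(q)\cdot(q-m_b)+O(Y).$$
The inner sum has two terms, with opposite vectors $q-m_b$. It is therefore $O(R^{-2})$, and it vanishes unless $b\subset\Lambda$. This proves (12).

Put $y=t\rho(s)+R^2(\rho(s)-\rho(t))$. By (F3),
$$\mathbb E\int_s^tY(\sigma(r))\,dr\le Cy.$$
By Dynkin's formula and (12), $X_t-X_s$ is the sum of a drift term with $L^1$ norm at most $Cy$ and a martingale increment with variance at most $Cy$. Hence
$$\mathbb E|X_t-X_s|\le C(y+1).$$
Finally, $\operatorname{Var}X_s\le CR^2s^2$ by (F1), so $\mathbb E|X_s-\mathbb EX_s|\le CRs$. $\blacksquare$

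## 6. Proof of Theorem 1

Replacing $p$ by $1-p$ does not change $\rho(t)$, so assume $p\ge1/2$.

We use the following result. For bond percolation on $\mathbb Z^2$, let $\mathcal C(a,b)$ be the event that an open path crosses $[-a,a]\times[-b,b]$ from left to right.

> **Theorem** (Köhler-Schindler and Tassion [KT, Theorem 1]). For every $r\ge1$ there is an increasing homeomorphism $\Psi_r$ of $[0,1]$ with the following property. Every positively associated bond percolation measure that is invariant under the symmetries of $\mathbb Z^2$ satisfies
> $$\mathbb P(\mathcal C(rm,m))\ge\Psi_r\big(\mathbb P(\mathcal C(m,rm))\big)\qquad\text{for all }m\ge1.$$

**Lemma 7.** *Let $G$ be the event that every cluster of $\sigma(t)$ meeting $[-R-1,R+1]^2$ is $8R$-small. There is an absolute constant $\kappa>0$ such that $\mathbb P(G)\ge\kappa$ for all $t\ge0$ and all integers $R\ge4$.*

*Proof.* Declare a dual edge open unless the bond it crosses has two minus endpoints. By (F1) and (F2), this percolation process on the dual lattice is invariant and positively associated.

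A left-right minus crossing and a top-bottom plus crossing of $\{-R,\dots,R\}^2$ cannot both occur. Since $p\ge1/2$, the second is at least as likely as the first. So the first has probability at most $1/2$. By planar duality, a dual square of side $2R$ has an open crossing in a given direction with probability at least $1/2$.

By the theorem above, a dual $8R\times2R$ rectangle is crossed in the long direction with probability at least $\Psi_4(1/2)$. Four such crossings give an open circuit around the hole of the annulus
$$(\tfrac12,\tfrac12)+\big([-4R,4R]^2\setminus(-2R,2R)^2\big).$$
By positive association, they all occur with probability at least $\kappa=\Psi_4(1/2)^4$. No cluster crosses an open dual circuit, so $G$ then holds. $\blacksquare$

On $G$, every wall contributing to $X_t$ belongs to an $8R$-small cluster. Hence
$$9R^2\rho_{8R}(t)\ge\mathbb E[X_t\mathbf 1_G]\ge\kappa\,\mathbb EX_s-\mathbb E|X_t-\mathbb EX_s|.$$
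By Lemma 6, for $1\le s\le t$,
$$9\rho_{8R}(t)\ge\kappa\rho(s)-C_2\Big(\frac t{R^2}\,\rho(s)+\rho(s)-\rho(t)+\frac sR\Big).\tag{13}$$

**Claim.** *There are absolute constants $\delta\in(0,1/4)$ and $s_0>1$ such that, for all $s\ge s_0$,*
$$\rho(s^4)\le\max\{(1-\delta)\rho(s),\ s^{-\delta}\}.$$

*Proof.* Fix $K\ge4$ with $C_2/K^2\le\kappa/6$. Let $\delta<\min\{1/4,\ \kappa/(6C_2)\}$; we will restrict $\delta$ further below. Suppose the inequality fails at a large $s$. Since $\rho$ is nonincreasing,
$$\rho(s)>s^{-\delta},\qquad\rho(s)-\rho(s^4)<\delta\rho(s).\tag{14}$$

For $t\in[s^3,s^4]$, take $R=\lceil K\sqrt t\,\rceil$. Then $t/R^2\le K^{-2}$ and $s/R\le s^{-1/2}\le s^{-1/4}\rho(s)$. For large $s$, each of the three errors in (13), namely
$$C_2\,t\rho(s)/R^2,\qquad C_2\big(\rho(s)-\rho(t)\big),\qquad C_2\,s/R,$$
is thus at most $\kappa\rho(s)/6$. It follows that $\rho_{8R}(t)\ge\kappa\rho(s)/18$. By (10),
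$$\frac{\kappa\rho(s)}{18}\le8C_1R\,\ell^2D(t)+\frac{8C_1R}{\ell^2}\,\rho(s).$$

Choose $\ell=\lceil(288C_1R/\kappa)^{1/2}\rceil$. The last term is then at most half of the left side. Moreover $R\ell^2\le Ct$. Therefore
$$D(t)\ge\frac{c_0\,\rho(s)}t\qquad(s^3\le t\le s^4),$$
where $c_0>0$ is an absolute constant that does not depend on $\delta$.

Integrate over $[s^3,s^4]$. Apply (11) with $\beta=3\log s$ and $\gamma=\delta\log s$, and use (14):
$$c_0\,\rho(s)\log s\le4\delta\rho(s)\log s+4s^{-\delta}+s^{-2}\le\rho(s)\,(4\delta\log s+5).$$
This is impossible if $\delta\le c_0/8$ and $s$ is large. $\blacksquare$

Enlarge $s_0$ so that $s_0^{-\delta}\le1-\delta$, and put $s_j=s_0^{4^j}$. Then $s_j^{-\delta}\le(1-\delta)^{j+1}$. Since $\rho\le2$, the Claim gives by induction
$$\rho(s_j)\le2(1-\delta)^j.$$
As $\rho$ is nonincreasing, we conclude that
$$\rho(t)\le C(\log t)^{-c},\qquad c=\frac{-\log(1-\delta)}{\log4}.$$

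Finally, the probability that $\sigma(t)$ is not constant on a given $r\times r$ square of sites is at most $r^2\rho(t)$, which tends to $0$. For $p=1/2$ the two constant values are equally likely. Hence the law of $\sigma(t)$ converges weakly to $\frac12\delta_++\frac12\delta_-$. $\blacksquare$
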